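\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{conj}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Macdonald growth on the torus]
{Stationary measures and anisotropic KPZ signature of Macdonald growth
via elliptic Ruijsenaars operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Macdonald push-block dynamics is a $(2+1)$-dimensional growth model
with two parameters $q,t\in[0,1)$. In general it is neither local nor
determinantal. For all $q,t$ we find its stationary measure on the
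torus, which is a product of theta functions. We compute the speed of
growth at every non-frozen slope and prove that its Hessian has negative
determinant.
\end{abstract}

\maketitle

\section{Introduction}

The push-block dynamics of Macdonald processes was defined by A.~Borodin
and I.~Corwin~\cite[\S2.3.3]{bc}, see also~\cite[\S5.5]{bp}. It moves an
array of interlacing particles, or equivalently it grows a stepped
surface. D.~Wolf~\cite{w} predicted that the universality class of such
a model is determined by the speed of growth $v$, viewed as a function
of the slope. The inequality $\det\Hess v\leq0$ is the signature of the
anisotropic KPZ class.

For $q=t$ the model is that of Borodin and Ferrari~\cite{bf}. It is
determinantal, and its stationary measures, speed and signature are
known~\cite{bf,to,cf}. For $t=0$, Corwin and Toninelli~\cite{ct} found
the stationary measure on the torus and left the KPZ behavior open; a
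Gaussian limit $q\to1$ was analyzed in~\cite{bct}. Borodin and
Toninelli~\cite[\S1.2]{bt} singled out the case $t=0$ as one that is not
accessible to explicit computation, and raised the problem of proving
$\det\Hess v\leq0$ for it. Other non-determinantal growth models
preserve six-vertex measures~\cite{bb,np}, and~\cite{np} computes the
speed for a one-parameter family of slopes. For $t\ne0,q$ the Macdonald
jump rates have infinite range, and we know of no earlier description of
the stationary measure on the torus.

In this note we solve these problems of stationary measure, speed and
signature for the whole Macdonald family. Theorem~\ref{stat} gives the
stationary measure. Theorem~\ref{main} expresses the speed through a
linear integral equation and shows that $\det\Hess v<0$ at every
non-frozen slope, for all $q,t\in[0,1)$. The Jack limit is treated in
Theorem~\ref{jack}. Here the speed is the limit of the stationary speeds
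on $L\times N$ tori, with $N\to\infty$ first. We do not construct the
dynamics on the infinite lattice, and we do not prove logarithmic
fluctuations (see Conjecture~\ref{conj}).

Suppose that a row has $m$ particles and $K$ holes. We identify the
row-to-row transfer matrix with the generating function of the operators
of Noumi and Sano~\cite{ns}, at the elliptic nome $p=q^Kt^m$.
Stationarity follows because they commute with the Ruijsenaars
operators. The Wronski relation between the two families then takes the
place of Bethe equations. We use it to show that the Perron--Frobenius
eigenvalue of the transfer matrix has all its zeros on the unit circle,
and to find their limiting density.

\section{Interlacing arrays on the torus and Macdonald dynamics}

\subsection{Rows}
Fix $q,t\in[0,1)$ and integers $m,K\geq2$. Put $L=m+K$ and $p=q^Kt^m$.
A \emph{row} is a nondecreasing sequence of integers
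$\lambda=(\lambda_j)_{j\in\Z}$ with $\lambda_{j+m}=\lambda_j+K$. Its
particles occupy the sites $\lambda_j+j$ of $\Z/L\Z$. Two rows occupy
the same sites if and only if they differ by a power of the relabeling
$(\tau\lambda)_j=\lambda_{j+1}+1$. We denote by $X$ the finite set of
rows modulo $\tau$.

Put $|\lambda|=\lambda_1+\dots+\lambda_m$, so that
$|\tau\lambda|=|\lambda|+L$. We write $\lambda\prec\nu$ if
$\lambda_j\leq\nu_j\leq\lambda_{j+1}$ for all $j$. For $I\subset\Z/m\Z$
let $\delta_I$ be the $m$-periodic indicator sequence of $I$, and let
$\delta_j=\delta_{\{j\}}$.

\subsection{Weights}
Let $(u;p)_\infty=\prod_{i\geq0}(1-p^iu)$. For $0\leq s\leq K$ and
$0\leq r\leq m$ we set, with $0^0=1$,
$$[s,r]=(q^st^r;p)_\infty\,(q^{K-s}t^{m-r};p)_\infty=[K-s,m-r].$$
This number is continuous in $(q,t)\in[0,1)^2$. It is positive, except
that $[0,0]=[K,m]=0$. Define positive numbers
\begin{align*}
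F_\lambda(j,c)&=\prod_{b=1}^{m}
\frac{[\lambda_{j+b}-c+1,\,b-1]}{[\lambda_{j+b}-c,\,b]}
&&(\lambda_j<c\leq\lambda_{j+1}),\\
B_j(\nu)&=\prod_{b=1}^{m-1}
\frac{[\nu_{j+b}-\nu_j-1,\,b+1]}{[\nu_{j+b}-\nu_j,\,b]}
&&(\nu_j<\nu_{j+1}),\\
W(\lambda,\nu)&=\prod_{j=1}^m\ \prod_{c=\lambda_j+1}^{\nu_j}F_\lambda(j,c)
&&(\lambda\prec\nu).
\end{align*}
We put $W(\lambda,\nu)=0$ if $\lambda\not\prec\nu$. For
$\lambda\prec\nu$ we define the \emph{jump rate}
\begin{equation}\label{rate}
R_j(\lambda,\nu)=B_j(\nu)F_\lambda(j,\nu_j+1)
=\frac{W(\lambda,\nu+\delta_j)B_j(\nu)}{W(\lambda,\nu)}
\end{equation}
if $\nu_j<\lambda_{j+1}$, and $R_j(\lambda,\nu)=0$ otherwise.

\subsection{The dynamics}
Fix positive integers $N,w$ with $m/L+w/N<1$. A \emph{configuration} is
a sequence of rows $\eta=(\eta^k)_{k\in\Z}$ such that
$\eta^{k-1}\prec\eta^k$ and $\eta^{k+N}=\tau^w\eta^k$, taken modulo the
simultaneous action of $\tau$. The set $\Omega$ of configurations is the
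state space $\Omega_{L,N;m,w}$ of~\cite{ct}. It is the set of lozenge
tilings of the $L\times N$ torus in which the three kinds of lozenges
have densities $m/L$, $w/N$ and $1-m/L-w/N$. Thus $m/L$ and $w/N$ are
affine coordinates of the slope.

For $1\leq k\leq N$ and $j\in\Z/m\Z$, the \emph{move} $(k,j)$ occurs at
rate $R_j(\eta^{k-1},\eta^k)$. Let $l\geq k$ be maximal with
$\eta^l_j=\eta^k_j$. The move adds $\delta_j$ to the rows
$\eta^k,\dots,\eta^l$, and changes their periodic images accordingly.
Every configuration satisfies
\begin{equation}\label{short}
\eta^{k+N-1}_j=\eta^{k-1}_{j+w}+w>\eta^k_j .
\end{equation}
So a move changes at most $N-1$ rows in a period, and the rows $k-1$ and
$l+1$ stay fixed. A move of positive rate preserves interlacing. The
resulting Markov chain is irreducible, since by~\cite[Lemma~1]{ct} the
jumps of single particles already connect $\Omega$.

\begin{rem}
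Let $f_b(d)=(1-q^dt^{b-1})/(1-q^{d-1}t^b)$. Expanding the brackets shows
that a nonzero rate $R_j(\lambda,\nu)$ equals
$$\prod_{b\geq1}
\frac{f_b(\lambda_{j+b}-\nu_j)\,f_b(\nu_j-\nu_{j-b}+1)}
{f_{b+1}(\nu_{j+b}-\nu_j)\,f_b(\nu_j-\lambda_{j-b+1}+1)}$$
times a constant which depends only on $q,t,m,K$ and tends to $1$ as
$m,K\to\infty$. This product is the Macdonald push-block rate
of~\cite{bc,bp}, written for periodic rows listed in increasing order.
For $t=0$ we recover the rates and weights of~\cite{ct}. For $q=t$ all
nonzero rates and weights equal $1$.
\end{rem}

\begin{thm}\label{stat}
For all $q,t\in[0,1)$, the unique stationary probability measure on
$\Omega$ is $\wt(\eta)/Z$, where
$$\wt(\eta)=\prod_{k=1}^NW(\eta^{k-1},\eta^k),\qquad
Z=\sum_{\eta\in\Omega}\wt(\eta).$$
\end{thm}

\section{Proof of Theorem~\ref{stat}}\label{proofstat}

\subsection{Elliptic difference operators}
For $0<p<1$, the function
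$\langle u\rangle=u^{-1/2}(u;p)_\infty(p/u;p)_\infty$ is an odd Jacobi
theta function of $\log u$. Let $T_j$ be the shift $x_j\mapsto qx_j$,
acting on functions of $x_1,\dots,x_m$. Put
\begin{align*}
\mathsf D_r&=\sum_{|I|=r}\ \prod_{j\in I,\,i\notin I}
\frac{\langle tx_j/x_i\rangle}{\langle x_j/x_i\rangle}\prod_{j\in I}T_j,\\
\mathsf H_s&=\sum_{\substack{n_1+\dots+n_m=s\\ n_j\geq0}}\ \prod_{j<i}
\frac{\langle q^{n_i-n_j}x_i/x_j\rangle}{\langle x_i/x_j\rangle}
\prod_{i,j=1}^m\prod_{k=1}^{n_j}
\frac{\langle tq^{k-1}x_j/x_i\rangle}{\langle q^kx_j/x_i\rangle}
\prod_{j=1}^mT_j^{n_j}.
\end{align*}
The commutativity of the $\mathsf D_r$ is due to Ruijsenaars~\cite{r}.
The rest of the next statement is Theorems~1.1 and~1.2 of~\cite{ns}.

\begin{thm}\label{NS}
All the operators $\mathsf D_r,\mathsf H_s$ commute with each other, and
$\sum_{r+s=l}(-1)^r\langle q^st^r\rangle\mathsf D_r\mathsf H_s=0$ for
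every $l\geq1$.
\end{thm}

\subsection{Restriction to rows}
For a row $\lambda$ and $I\subset\Z/m\Z$ put
$$V(\lambda)=\prod_{1\leq j<i\leq m}[\lambda_i-\lambda_j,\,i-j],\qquad
A_I(\lambda)=\prod_{j\in I}\ \prod_{\substack{0<b<m\\ j+b\notin I}}
\frac{[\lambda_{j+b}-\lambda_j,\,b-1]}{[\lambda_{j+b}-\lambda_j,\,b]}.$$
The function $V$ is positive and $\tau$-invariant. We have
$A_I(\lambda)>0$ if $\lambda+\delta_I$ is a row, and $A_I(\lambda)=0$
otherwise. We define matrices $D_r$ $(0\leq r\leq m)$, $W_s$
$(0\leq s\leq K)$ and $B$, indexed by rows, through their nonzero
entries:
\begin{gather*}
D_r(\lambda,\lambda+\delta_I)
=\frac{V(\lambda)A_I(\lambda)}{V(\lambda+\delta_I)}\quad(|I|=r),\\
W_s(\lambda,\nu)=W(\lambda,\nu)\quad(|\nu|-|\lambda|=s),\qquad
B(\nu+\delta_j,\nu)=B_j(\nu).
\end{gather*}
They commute with $\tau$, and $W=\sum_sW_s$. The matrix $D_m$ is the
translation by one site. The symmetry $[s,r]=[K-s,m-r]$ gives
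$B=D_{m-1}D_m^{-1}$.

To restrict Theorem~\ref{NS} to rows, one checks that no denominator
vanishes and that every coefficient leading out of the set of rows is
zero. This method is used for periodic Gelfand--Tsetlin patterns
in~\cite{ffnr,ts}, and for the operators $\mathsf D_r$ in~\cite{dg}.

\begin{prop}\label{comm}
The matrices $D_r,W_s,B$ commute with each other, and
\begin{equation}\label{wronski}
\sum_{r+s=l}(-1)^r[s,r]\,D_rW_s=0\qquad(0\leq l\leq L).
\end{equation}
\end{prop}

\begin{proof}
By continuity we may assume that $q,t>0$ and that $\log q/\log t$ is
irrational. Then $[s,r]$ is defined for all integers $s,r$, it vanishes
only on $\Z\cdot(K,m)$, and
\begin{equation}\label{quasi}
\langle q^st^r\rangle=q^{-s/2}t^{-r/2}[s,r],\qquad
[s+K,r+m]=-q^{-s}t^{-r}[s,r].
\end{equation}
We evaluate the coefficients of $\mathsf D_r,\mathsf H_s$ at
$x_j=q^{\lambda_j}t^j$, where $\lambda$ is a row. Each denominator has
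the form $\langle q^dt^b\rangle$, with $0<|b|<m$ or with $b=0<d$. So it
is nonzero.

Put $\hat\jmath=j-\frac{m+1}2$. Using oddness and~\eqref{quasi}, we move
the index $i$ into the range $j<i\leq j+m$. In $\mathsf D_r$ this affects
$\sum_{j\in I}(j-1)-\binom r2$ pairs $(j,i)$, and the coefficient of
$\prod_{j\in I}T_j$ becomes $t^{-\sum_{j\in I}\hat\jmath}A_I(\lambda)$.
In $\mathsf H_s$, the factors with given $j$ and $k$ multiply to
$(q/t)^{\hat\jmath+1/2}F_\lambda(j,\lambda_j+k)$, with $F$ extended by
the same formula. This contains the factor $[0,0]$ when
$\lambda_j+k=\lambda_{j+1}+1$. Hence only the terms with
$\lambda\prec\nu:=\lambda+\sum n_j\delta_j$ survive. For them the
product over $j<i$ equals $q^{-\sum\hat\jmath n_j}V(\nu)/V(\lambda)$.

Thus both families act on functions on the set of rows. With
$\gamma(\lambda)=t^{\sum_{j=1}^m\hat\jmath\lambda_j}/V(\lambda)$, their
matrices are
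$$\mathsf D_r(\lambda,\nu)=\frac{\gamma(\lambda)}{\gamma(\nu)}D_r(\lambda,\nu),
\qquad
\mathsf H_s(\lambda,\nu)
=(q/t)^{s/2}\frac{\gamma(\lambda)}{\gamma(\nu)}W_s(\lambda,\nu),$$
and $\mathsf H_s$ acts by zero for $s>K$. Since
$\langle q^st^r\rangle(q/t)^{s/2}=t^{-(r+s)/2}[s,r]$, the proposition
follows from Theorem~\ref{NS}. The case $l=0$ is trivial.
\end{proof}

\subsection{Balance of rates}
For $\lambda\prec\nu$ put
$$R'_j(\lambda,\nu)=
\frac{B_j(\lambda-\delta_j)W(\lambda-\delta_j,\nu)}{W(\lambda,\nu)}$$
if $\lambda_j>\nu_{j-1}$, and $R'_j(\lambda,\nu)=0$ otherwise. The
$(\lambda,\nu)$ entry of the identity $WB=BW$ gives
\begin{equation}\label{sum}
\sum_{j=1}^mR_j(\lambda,\nu)=\sum_{j=1}^mR'_j(\lambda,\nu).
\end{equation}
If moreover $\lambda_j=\nu_j<\lambda_{j+1}$, the $(\lambda+\delta_j,\nu)$
entry has one term on each side:
\begin{equation}\label{push}
B_j(\lambda)\,W(\lambda,\nu)=W(\lambda+\delta_j,\nu+\delta_j)\,B_j(\nu).
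\end{equation}

\begin{proof}[Proof of Theorem~\ref{stat}]
As in~\cite{ct}, we index the moves entering a configuration by their
top particle. Let the move $(k,j)$ take $\eta$ to $\tilde\eta$ and change
the rows $k,\dots,l$. Apply~\eqref{rate}, and then~\eqref{push} to the
pairs of rows $(k,k+1),\dots,(l-1,l)$. We obtain
\begin{equation}\label{skew}
\wt(\eta)\,R_j(\eta^{k-1},\eta^k)
=\wt(\tilde\eta)\,R'_j(\tilde\eta^l,\tilde\eta^{l+1}).
\end{equation}

Conversely, take $\tilde\eta$ and $(l,j)$ with
$\tilde\eta^l_j>\tilde\eta^{l+1}_{j-1}$. Let $k$ be minimal with
$\tilde\eta^k_j=\tilde\eta^l_j$. By~\eqref{short} we have $l-k\leq N-2$.
Subtracting $\delta_j$ from the rows $k,\dots,l$ preserves interlacing,
because $\tilde\eta^i_{j-1}\leq\tilde\eta^{l+1}_{j-1}<\tilde\eta^l_j$ for
$i\leq l+1$. This produces the unique move into $\tilde\eta$ with top
particle $(l,j)$.

By~\eqref{skew}, the total flow into $\tilde\eta$ is
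$\wt(\tilde\eta)\sum_{l,j}R'_j(\tilde\eta^l,\tilde\eta^{l+1})$.
By~\eqref{sum}, it equals the total flow out of $\tilde\eta$.
\end{proof}

\section{Speed of growth and its Hessian}

\subsection{Stationary speed}
A unit step of a particle changes the height of the surface by one at
one of the $LN$ points of the torus. We define $v_{L,N}$ as the
stationary mean number of unit steps per unit time, divided by $LN$. A
move which changes the rows $k,\dots,l$ counts as $l-k+1$ steps.

\subsection{An integral equation}
Consider the even real analytic function
$$J(x)=\frac1\pi\sum_{n\geq1}\frac{q^n-t^n}{1-q^n}\cos nx$$
on the circle $\R/2\pi\Z$. The operator $f\mapsto f+J*f$ has eigenvalues
$1$ and $(1-t^n)/(1-q^n)$, all at least $1-t$. Hence its compression to
$L^2[-\phi,\phi]$ is invertible for every $\phi\in[0,\pi]$. So for a
smooth function $f$ on the circle there is a unique $f^\dr$ with
\begin{equation}\label{lieb}
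f^\dr(x)+\int_{-\phi}^{\phi}J(x-x')f^\dr(x')\,dx'=f(x)
\qquad\text{for all }x.
\end{equation}
Rescaling the interval to $[-1,1]$ shows that $f^\dr$ is smooth in
$(\phi,x)$. If $f$ is even or odd, so is $f^\dr$. We put
$$\xi=1^\dr,\qquad \zeta=\xi(\phi),\qquad
\rho=\frac1{2\pi}\int_{-\phi}^\phi\xi(x)\,dx.$$
Let $\mu$ and $\bar\mu$ be the restrictions of $\xi(x)dx/2\pi$ to
$[-\phi,\phi]$ and to its complement. Then
\begin{equation}\label{holes}
\mu+\bar\mu+J*\mu=dx/2\pi .
\end{equation}

In Bethe ansatz terminology $\xi$ is the dressed charge, and the
differentiation rules in the next proof are standard~\cite{kbi}. An
identity for the six-vertex model which is analogous to part b) appears
in~\cite{rs}.

\begin{lem}\label{wave}
a) We have $\zeta>0$ and $d\rho/d\phi=\zeta^2/\pi$. The map
$\phi\mapsto\rho$ is a diffeomorphism of $[0,\pi]$ onto $[0,1]$.

b) Put $\omega=\pi/\zeta^2$. For every smooth even function $f$ on the
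circle,
$$\frac{d^2}{d\rho^2}\int f\,d\mu=\omega^2\int f''\,d\mu,\qquad
\frac{d^2}{d\rho^2}\int f\,d\bar\mu=\omega^2\int f''\,d\bar\mu.$$
\end{lem}

\begin{proof}
Put $J_\pm(x)=J(x\mp\phi)$, and let $(\cdot,\cdot)$ be the scalar product
of $L^2[-\phi,\phi]$. The map $g\mapsto g^\dr$ is symmetric, so
$g^\dr(\phi)=g(\phi)-(g,J_+^\dr)$. Let $f$ be even. Differentiating
\eqref{lieb}, and integrating by parts in the second case, we get
\begin{equation}\label{der}
\partial_\phi f^\dr=-f^\dr(\phi)(J_+^\dr+J_-^\dr),\qquad
\partial_xf^\dr=(f')^\dr+f^\dr(\phi)(J_+^\dr-J_-^\dr).
\end{equation}
If $\zeta=0$, the second formula with $f=1$ gives $\xi\equiv0$, which
contradicts~\eqref{lieb}. Since $\zeta=1$ at $\phi=0$, we get $\zeta>0$.

Put $M_f=\int f\,d\mu$. The first formula in~\eqref{der} gives
$dM_f/d\phi=\zeta f^\dr(\phi)/\pi$. Taking $f=1$ proves a), because
$\xi\equiv1$ at $\phi=\pi$. It follows that
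\begin{equation}\label{first}
dM_f/d\rho=f^\dr(\phi)/\zeta .
\end{equation}
Adding the two formulas~\eqref{der} at $x=\phi$ gives
$$\frac d{d\phi}\big(f^\dr(\phi)\big)
=(f')^\dr(\phi)-2f^\dr(\phi)J_-^\dr(\phi).$$
Using this for $f$ and for $1$, we obtain
$d^2M_f/d\rho^2=\pi(f')^\dr(\phi)/\zeta^3$. On the other hand,
$$2\pi M_{f''}=2\zeta f'(\phi)-(f',\xi')
=2\zeta f'(\phi)-2\zeta(f',J_+^\dr)=2\zeta(f')^\dr(\phi).$$
This proves b) for $\mu$. The case of $\bar\mu$ follows, since
$\int f\,d\bar\mu=\int f\,dx/2\pi-M_{f+J*f}$ by~\eqref{holes}.
\end{proof}

\subsection{Main theorem}
From now on we regard $\phi,\mu,\bar\mu,\omega$ as functions of $\rho$.

\begin{thm}\label{main}
Let $q,t\in[0,1)$, and let $\rho,\sigma>0$ satisfy $\rho+\sigma<1$.

a) There is a unique $a>0$ such that
$$\sigma=\frac1\pi\int_\phi^\pi
\frac{a^2-a\cos x}{1-2a\cos x+a^2}\,\xi(x)\,dx.$$
If first $N\to\infty$ with $w/N\to\sigma$, and then $L\to\infty$ with
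$m/L\to\rho$, the stationary speed $v_{L,N}$ converges to
$$v(\rho,\sigma)=\frac1{\pi a}\int_0^\phi\xi(x)\cos x\,dx.$$

b) The function $v$ is smooth, and $\det\Hess v(\rho,\sigma)<0$.
\end{thm}

\begin{rem}\label{free}
For $q=t$ we have $\xi=1$, $\phi=\pi\rho$ and
$\pi\sigma=-\arg(1-ae^{i\phi})$. Thus
$a=\sin\pi\sigma/\sin\pi(\rho+\sigma)$, and we recover the speed
of~\cite{bf,cf}:
$$v_0(\rho,\sigma)=\frac{\sin\pi\rho\,\sin\pi(\rho+\sigma)}{\pi\sin\pi\sigma}.$$
\end{rem}

\section{Proof of Theorem~\ref{main}}

\subsection{Perron--Frobenius eigenvalues}
We let $D_r,W_s,B$ act on $\tau$-invariant functions, that is, on
functions on $X$. Suppose $\lambda\leq\nu$ entrywise and $\lambda\ne\nu$.
If $\lambda_j<\nu_j$ and $\lambda_j=\lambda_{j+1}$, then also
$\lambda_{j+1}<\nu_{j+1}$. Hence some $\lambda+\delta_j$ is a row
$\leq\nu$. So $\nu$ can be reached from $\lambda$ by single steps, and
$D_1,W_1$ are irreducible on $X$.

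Let $h>0$ be the Perron--Frobenius eigenvector of $D_1$. Its eigenvalue
is simple, so Proposition~\ref{comm} gives $D_rh=e_rh$ and $W_sh=g_sh$.
The numbers $e_r,g_s$ are positive and continuous in $(q,t)$. They are
the spectral radii of $D_r,W_s$, and $e_0=e_m=g_0=1$. We have
\begin{equation}\label{eg}
\sum_{r+s=l}(-1)^r[s,r]\,e_rg_s=0\qquad(0\leq l\leq L).
\end{equation}
Put $E(z)=\sum_re_rz^r$ and $G(z)=\sum_sg_sz^s$.

\begin{lem}\label{pal}
We have $e_r=e_{m-r}$ and $g_s=g_{K-s}$. In particular $Bh=e_1h$.
\end{lem}

\begin{proof}
The reflection $\lambda^*_j=-\lambda_{-j}$ acts on $X$ and preserves $V$.
If $I^*$ is the complement of $-I$, then
$A_{I^*}(\lambda^*)=A_I(\lambda)$ and
$\lambda^*+\delta_{I^*}=(\lambda+\delta_I)^*+1$. So $D_r$ is conjugate to
$D_{m-r}D_m^{-1}$. Comparing spectral radii gives $e_r=e_{m-r}$.

It follows that the sequence $(g_{K-s})$ also solves~\eqref{eg}. Since
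$[l,0]\ne0$ for $1\leq l\leq K$, a solution is determined by its initial
term. Thus $g_{K-s}=g_Kg_s$, and $s=K$ gives $g_K=1$.
\end{proof}

\begin{prop}\label{cyl}
Fix $m,K$, and let $N\to\infty$ with $w/N\to\sigma\in(0,K/L)$. Then
$v_{L,N}\to e_1/(La)$, where $a>0$ is the unique solution of
$aG'(a)/G(a)=\sigma L$.
\end{prop}

\begin{proof}
Consider a configuration $\eta$ and a move $(k,j)$ which changes the
$N$-th row, so that $k\leq N\leq l$. By~\eqref{short}, $k\geq2$. Put
$\nu^i=\eta^i$ for $0\leq i<k$ and $\nu^i=\eta^i+\delta_j$ for
$k\leq i\leq N$. Then
\begin{equation}\label{chain}
\nu^0\prec\nu^1\prec\dots\prec\nu^N=\tau^w\nu^0+\delta_j,
\end{equation}
and~\eqref{rate}, \eqref{push} give
$$\wt(\eta)R_j(\eta^{k-1},\eta^k)
=B(\nu^N,\tau^w\nu^0)\prod_{i=1}^NW(\nu^{i-1},\nu^i).$$
Every chain~\eqref{chain} arises exactly once. Indeed, $k$ must be the
least index with $\nu^k_j=\nu^N_j$. It is at least $2$, since
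$\nu^N_j>\nu^0_{j+1}\geq\nu^1_j$. Subtracting $\delta_j$ from
$\nu^k,\dots,\nu^N$ preserves interlacing, since
$\nu^i_{j-1}\leq\nu^N_{j-1}<\nu^N_j$.

By translation invariance all rows have the same mean number of steps.
With $T(z)=\sum_sz^sW_s$ and traces taken over $X$, we therefore have the
exact formula
$$v_{L,N}=\frac{Z'}{LZ},\qquad Z=[z^{wL}]\Tr T(z)^N,\qquad
Z'=[z^{wL+1}]\Tr\big(T(z)^NB\big).$$
Both $\Tr T(z)^N$ and $z^{-1}\Tr(T(z)^NB)$ are polynomials in $z^L$. So
$Z$ and $Z'$ are $L$ times the corresponding Cauchy integrals over the
arc $z=ae^{ix}$, $|x|\leq\pi/L$, for any $a>0$.

Let $\Pi$ be the spectral projection of $D_1$ onto the line of $h$. It
commutes with $T(z)$ and $B$. We claim that $(1-\Pi)T(z)$ has spectral
radius less than $G(a)$ on this arc. For $x=0$ this holds because $T(a)$
is primitive. If it failed for some $x\ne0$, Wielandt's theorem would
make $T(z)$ similar to a unimodular multiple of $T(a)$. Then
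$|\Tr T(z)^L|=\Tr T(a)^L$. But this polynomial has nonnegative
coefficients, and those of $z^0$ and $z^L$ are positive, since
$\tau\lambda$ is reached from $\lambda$ in $L$ single steps. So
$e^{iLx}=1$, a contradiction.

Also $|G(ae^{ix})|<G(a)$ for $\pi/L\leq|x|\leq\pi$. Hence, locally
uniformly in $a$, there is $\varrho<1$ such that
$$Z=L\,[z^{wL}]G(z)^N,\qquad Z'=Le_1\,[z^{wL+1}]G(z)^N$$
up to errors $O(\varrho^NG(a)^Na^{-wL})$. Choose $a=a_N$ with
$aG'(a)/G(a)=wL/N$. Then $G(az)/G(a)$ is the generating function of a law
with support $\{0,\dots,K\}$ and mean $wL/N$, and these laws converge as
$N\to\infty$. By the local central limit theorem, the coefficients of
$z^{wL}$ and $z^{wL+1}$ in its $N$-th power are asymptotic to the same
positive multiple of $N^{-1/2}$. Thus $Z'/Z\sim e_1/a_N$.
\end{proof}

\subsection{Zeros of the eigenvalues}
We locate the zeros of $E$ and $G$ by continuity from the free fermion
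point, a strategy which goes back to Yang and Yang~\cite{yy}. Put
$$\kappa=\max(q,t),\qquad P_k(z)=E(-t^kz)\,G(q^kz)\quad(k\geq0).$$
Since $p\leq\kappa^L$, the hypothesis of the next proposition holds for
all large $L$.

\begin{prop}\label{roots}
Assume that $\sqrt p\leq(1-\kappa)^2/64$.

a) The polynomial $P_0$ has $L$ simple zeros on the unit circle, and
$|P_0/P_1|\leq3$ on the closed unit disc.

b) If $z_1$ is a zero of $E(-z)$ and $z_2$ is a zero of $G(z)$, then
$|\arg z_1|<|\arg z_2|$, where $\arg\in(-\pi,\pi]$.
\end{prop}

\begin{proof}
Let $\Theta(u)=\sum_{k\geq1}(-1)^{k-1}p^{k(k-1)/2}u^k$. The Jacobi triple
product reads
$$(p;p)_\infty[s,r]=1-\Theta(q^st^r)-\Theta(q^{K-s}t^{m-r}).$$
Multiply~\eqref{eg} by $z^l$, sum over $l$, and use Lemma~\ref{pal}. We
get $P_0=U+U^*$, where
$$U=\sum_{k\geq1}(-1)^{k-1}p^{k(k-1)/2}P_k,\qquad
U^*(z)=(-1)^mz^LU(1/z).$$
Consider the following property:
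\begin{equation}\label{boot}
P_1\ne0\quad\text{and}\quad|U/P_1-1|\leq\tfrac12
\quad\text{on the closed unit disc.}
\end{equation}

\emph{Property~\eqref{boot} implies a).} The real polynomial $U$ has
degree at most $L$ and no zeros in the closed disc. So $S=U^*/U$ is a
Blaschke product of degree $L$. It takes the value $-1$ at $L$ distinct
points of the circle. Both claims now follow from $P_0=U(1+S)$.

\emph{Property~\eqref{boot} improves itself.} We have
$1+S(0)=1/\Theta(1)\geq1$. Harnack's inequality for the positive harmonic
function $\operatorname{Re}(1+S)$ gives $|1+S|\geq(1-\kappa)/2$ for
$|z|\leq\kappa$. Therefore
$$|P_1/P_0|\leq C:=4/(1-\kappa)\qquad(|z|\leq\kappa).$$
Write $P_1/P_0=\alpha\beta$, with $\alpha(z)=E(-tz)/E(-z)$ and
$\beta(z)=G(qz)/G(z)$. For $|u|\leq1$,
$$|1-tu|^2-t|1-u|^2=(1-t)(1-t|u|^2)\geq0 .$$
The zeros of $E$ and $G$ lie on the circle, so $|\alpha|\geq t^{m/2}$ in
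the open disc, and likewise $|\beta|\geq q^{K/2}$. Hence
$q^{K/2}|\alpha|\leq C$ and $t^{m/2}|\beta|\leq C$ for $|z|\leq\kappa$.
For $k\geq1$ and $|z|\leq1$ we obtain
$$p^k\,|P_{k+1}(z)/P_k(z)|=p^k\,|\alpha(t^kz)\beta(q^kz)|
\leq C^2\sqrt p\leq\tfrac14 .$$
The left side is the ratio of the moduli of consecutive terms of $U$. So
$|U/P_1-1|\leq\frac13$ on the closed disc.

\emph{Continuity.} Replace $(q,t)$ by $(cq,ct)$ with $0\leq c\leq1$,
keeping $m,K$ fixed. The hypothesis of the proposition persists. The set
of $c$ for which~\eqref{boot} holds contains $0$, where $U=P_1=1$. It is
open by the improvement above. It is also closed. Indeed, at a limit
point the zeros of $P_0$ still lie on the circle, so $P_1$ has no zeros
in the closed disc, and the inequality passes to the limit.
Thus~\eqref{boot} holds for all $c$, which proves a).

The zeros of $P_0$ stay simple along this path, and $E,G$ are real. So
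$|\arg z_1|$ never equals $|\arg z_2|$, and it suffices to prove b) at
$c=0$. There $P_0=1+(-1)^mz^L$. The matrix $D_1$ is the action on
$\bigwedge^m\mathbb C^L$, as a derivation, of a cyclic shift whose $L$-th
power is $(-1)^{m-1}$. So its eigenvalues are the sums of $m$ distinct
zeros of $P_0$, and $e_1$ has the largest real part among them. The zeros
of $E(-z)$ sum to $e_{m-1}=e_1$. Hence they are the $m$ zeros nearest to
$1$, namely $e^{i\pi(2j-m-1)/L}$ for $1\leq j\leq m$.
\end{proof}

\subsection{Thermodynamic limit}
On the strip $(0,1)\times\R$ we define smooth functions
$$\eps(\rho)=\int\cos x\,d\mu(x),\qquad
\Psi(\rho,u)=\int\log|1-e^{u+ix}|\,d\bar\mu(x),\qquad y=\Psi_{uu}.$$
The integrand of $\Psi$ is harmonic in $(u,x)$ away from $x=0$, and
$\bar\mu$ vanishes near $x=0$. So Lemma~\ref{wave}b) gives
\begin{equation}\label{pde}
\eps''=-\omega^2\eps,\qquad \Psi_{\rho\rho}=-\omega^2\Psi_{uu},\qquad
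y_{\rho\rho}=-\omega^2y_{uu}.
\end{equation}
The derivative $\Psi_u$ tends to $0$ as $u\to-\infty$, and to the mass
$1-\rho$ of $\bar\mu$ as $u\to+\infty$. Hence
\begin{equation}\label{mass}
\int_\R y(\rho,u)\,du=1-\rho.
\end{equation}

\begin{prop}\label{limit}
Let $L\to\infty$ with $m/L\to\rho\in(0,1)$. Then $e_1/L\to\eps(\rho)$,
and $L^{-1}\log G(e^u)\to\Psi(\rho,u)$ together with its
$u$-derivatives. Moreover $\eps>0$ and $y>0$ on the strip.
\end{prop}

\begin{proof}
Let $\mu_L$ and $\bar\mu_L$ give mass $1/L$ to the argument of each zero
of $E(-z)$ and of $G(z)$, respectively. These measures are even. The
$n$-th Taylor coefficient of $\log(P_0/P_1)$ at $0$ equals
$$-\frac Ln\Big((1-t^n)\int\cos nx\,d\mu_L
+(1-q^n)\int\cos nx\,d\bar\mu_L\Big).$$
This logarithm is holomorphic in the open disc, vanishes at $0$, and has
real part at most $\log3$. By the Borel--Carath\'eodory inequality, each
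coefficient is bounded uniformly in $L$.

It follows that every limit point $(\mu_\infty,\bar\mu_\infty)$ of
$(\mu_L,\bar\mu_L)$ satisfies~\eqref{holes}. In particular these two
positive measures have bounded densities. By Proposition~\ref{roots}b),
they are carried by an arc $[-\phi',\phi']$ and by its complement. So
$2\pi$ times the density of their sum solves~\eqref{lieb} for $f=1$ and
this arc. Since $\mu_\infty$ has mass $\rho$, Lemma~\ref{wave}a) gives
$\phi'=\phi$. Thus $\mu_L\to\mu$, $\bar\mu_L\to\bar\mu$, and the supports
of $\bar\mu_L$ stay away from $0$. This proves the convergence
statements.

The coefficients of $E$ and $G$ are positive. So $\eps\geq0$, and $\Psi$
is convex in $u$, that is, $y\geq0$. By~\eqref{pde}, \eqref{mass} and the
strong maximum principle, $y>0$. Finally, $\eps'(0)=1$ by~\eqref{first},
so $\eps$ is a nonzero solution of $\eps''=-\omega^2\eps$. It has no
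double zero, hence no zero in $(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}a)]
With $a=e^u$, the equation for $a$ reads $\Psi_u(\rho,u)=\sigma$. It has
a unique solution, because $\Psi_u$ increases strictly from $0$ to
$1-\rho$. The increasing functions $L^{-1}e^uG'(e^u)/G(e^u)$ converge to
$\Psi_u$. So the solutions in Proposition~\ref{cyl} converge to $a$, and
the speeds converge to $\eps(\rho)/a$.
\end{proof}

\subsection{The Hessian}
Equations~\eqref{pde} alone will give $\det\Hess v\leq0$, in agreement
with the mechanism proposed in~\cite{bt}. The strict inequality comes
from the following lemma.

\begin{lem}\label{strict}
The function $\Gamma=\eps y_\rho-\eps'y$ is negative on the strip.
\end{lem}

\begin{proof}
By~\eqref{pde}, $\Gamma_\rho=\omega^2\eps(y-y_{uu})$. Since
$\Gamma=\eps^2\partial_\rho(y/\eps)$, we get the elliptic equation
\begin{equation}\label{ell}
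\eps^2\,\partial_\rho\Big(\frac{\Gamma_\rho}{\omega^2\eps^2}\Big)
+\Gamma_{uu}-\Gamma=0 .
\end{equation}
To control the corner $(\rho,u)=(0,0)$, we convolve in $u$ with a smooth
compactly supported function $\psi\geq0$. Denote the results by
$\tilde y$ and $\tilde\Gamma=\eps\tilde y_\rho-\eps'\tilde y$. Then
$\tilde\Gamma$ also solves~\eqref{ell}. By~\eqref{pde} and~\eqref{mass},
$$0\leq\tilde y\leq(1-\rho)\|\psi\|_\infty,\qquad
|\tilde y_{\rho\rho}|\leq\|\omega\|_\infty^2\|\psi''\|_\infty .$$
The integral defining $\Psi$ shows that $\tilde y$ and
$\tilde y_{\rho\rho}=-\omega^2\tilde y_{uu}$ tend to $0$ as
$|u|\to\infty$, uniformly in $\rho$. On $(0,1)$ one has
$\|f'\|_\infty\leq2\|f\|_\infty+\|f''\|_\infty$. So $\tilde y_\rho$ is
bounded, and it also tends to $0$ uniformly as $|u|\to\infty$.

We have $\eps(0)=\eps(1)=0$ and $\eps'(0)=1$. Hence $\tilde\Gamma\to0$
uniformly as $|u|\to\infty$ or $\rho\to1$, and
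$\limsup_{\rho\to0}\sup_u\tilde\Gamma\leq0$. If $\tilde\Gamma$ were
positive somewhere, it would have a positive interior maximum,
contradicting~\eqref{ell}. As $\psi$ is arbitrary, $\Gamma\leq0$.

By the strong maximum principle, either $\Gamma<0$ everywhere or
$\Gamma\equiv0$. In the second case $y/\eps$ does not depend on $\rho$.
By~\eqref{mass}, neither does $(1-\rho)/\eps(\rho)$. This is false, since
$\eps(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}b)]
The map $(\rho,u)\mapsto(\rho,\sigma)=(\rho,\Psi_u)$ is a diffeomorphism
of the strip onto the triangle of slopes, with Jacobian $y>0$. In the
coordinates $(\rho,u)$ we have $v=\eps e^{-u}$. So $v$ is smooth and
$v_\sigma=-\eps e^{-u}/y$. By the chain rule, the bilinear form $\Hess v$
takes the following values on the images of $\partial_\rho,\partial_u$:
$$H_{ij}=\partial_i\partial_j(\eps e^{-u})
-v_\sigma\,\partial_i\partial_j\Psi_u\qquad(i,j\in\{\rho,u\}).$$
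Using~\eqref{pde} we find
$$H_{uu}=\eps e^{-u}(1+y_u/y),\qquad H_{\rho\rho}=-\omega^2H_{uu},\qquad
H_{\rho u}=e^{-u}\Gamma/y .$$
By Lemma~\ref{strict},
$\det\Hess v=-(\omega^2H_{uu}^2+H_{\rho u}^2)/y^2<0$.
\end{proof}

\section{The Jack limit and fluctuations}

\subsection{Specialization of the parameters}
Fix $\vartheta>0$, put $t=q^\vartheta$, and let $q\to1$. Put
$\Lambda=K+\vartheta m$. By the convergence of the $p$-gamma function to
Euler's and the reflection formula, the brackets $[s,r]$ converge, after
division by a common factor, to $\sin(\pi(s+\vartheta r)/\Lambda)$. The
common factor cancels in $W$, $B$, $D_r$ and in~\eqref{wronski}. The
limiting rates define the periodic version of the Jack dynamics of Gorin
and Shkolnikov~\cite{gs}, up to a constant time change.

\begin{thm}\label{jack}
Theorem~\ref{stat} holds for the Jack dynamics, with the brackets
replaced by these sines. The limit of $v_{L,N}$, taken as in
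Theorem~\ref{main}, equals
$$v(\rho,\sigma)=\frac d\vartheta\,
v_0\Big(\frac{\vartheta\rho}d,\frac\sigma d\Big),
\qquad d=1-\rho+\vartheta\rho,$$
and $\det\Hess v<0$ on the whole triangle of slopes.
\end{thm}

\begin{proof}
Proposition~\ref{comm} passes to the limit, and the sines have the same
symmetry and positivity as the brackets. So the proofs of
Theorem~\ref{stat}, Lemma~\ref{pal} and Proposition~\ref{cyl} apply
unchanged.

Put $\mathsf q=e^{i\pi/\Lambda}$ and $\mathsf t=e^{i\pi\vartheta/\Lambda}$.
The action of the Macdonald operators on constants~\cite[VI, \S\S3--4]{m}
gives
$\sum_Iz^{|I|}A_I(\lambda)=\prod_{j=1}^m(1+z\mathsf t^{2j-m-1})$. Hence
$h=V$, and $E(z)$ is this product. Relations~\eqref{eg} become
$$E(-\mathsf tz)\,G(\mathsf qz)=E(-z/\mathsf t)\,G(z/\mathsf q).$$
Since $\mathsf q^K\mathsf t^m=-1$, their unique solution with $g_0=1$ is
$G(z)=\prod_{s=1}^K(1+z\mathsf q^{2s-K-1})$. Now $\Lambda/L\to d$. So
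$e_1/L\to\frac d{\pi\vartheta}\sin(\pi\vartheta\rho/d)$, and $\bar\mu_L$
converges to the measure with constant density $d/2\pi$ on
$\pi\vartheta\rho/d\leq|x|\leq\pi$. The formula for $v$ follows as in
Remark~\ref{free}.

By Theorem~\ref{main}b) for $q=t$, the form $\Hess v_0$ has signature
$(+,-)$. So the Hessian of the homogeneous function
$x_3v_0(x_1/x_3,x_2/x_3)$ has signature $(+,-,0)$, and its kernel is the
radial direction. The function $\vartheta v$ is its restriction to the
affine plane $\{(\vartheta\rho,\sigma,1-\rho+\vartheta\rho)\}$. This plane
misses the origin, so $\Hess v$ has signature $(+,-)$.
\end{proof}

In view of Theorem~\ref{main}b), Wolf's prediction is that the height
fluctuations are logarithmic. The usual heuristic relation between the
dressed charge and correlations~\cite{kbi} suggests the following precise
form, which we have not proved.

\begin{conj}\label{conj}
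In the limit of Theorem~\ref{main}, the stationary measures converge
locally. Under the limiting measure, the variance of the number of
particles in $\ell$ consecutive sites of a row is asymptotic to
$\pi^{-2}\zeta^2\log\ell$ as $\ell\to\infty$.
\end{conj}

\begin{thebibliography}{99}

\bibitem{bb} A.~Borodin, A.~Bufetov, \emph{An irreversible local Markov
chain that preserves the six vertex model on a torus}, Ann. Inst. Henri
Poincar\'e Probab. Stat. 53 (2017).

\bibitem{bc} A.~Borodin, I.~Corwin, \emph{Macdonald processes}, Probab.
Theory Related Fields 158 (2014); arXiv:1111.4408.

\bibitem{bct} A.~Borodin, I.~Corwin, F.~L.~Toninelli, \emph{Stochastic
heat equation limit of a $(2+1)$d growth model}, Comm. Math. Phys. 350
(2017); arXiv:1601.02767.

\bibitem{bf} A.~Borodin, P.~L.~Ferrari, \emph{Anisotropic growth of
random surfaces in $2+1$ dimensions}, Comm. Math. Phys. 325 (2014).

\bibitem{bp} A.~Borodin, L.~Petrov, \emph{Nearest neighbor Markov
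dynamics on Macdonald processes}, Adv. Math. 300 (2016); arXiv:1305.5501.

\bibitem{bt} A.~Borodin, F.~L.~Toninelli, \emph{Two-dimensional
anisotropic KPZ growth and limit shapes}, J. Stat. Mech. (2018);
arXiv:1806.10467.

\bibitem{cf} S.~Chhita, P.~L.~Ferrari, \emph{A combinatorial identity for
the speed of growth in an anisotropic KPZ model}, Ann. Inst. Henri
Poincar\'e D 4 (2017).

\bibitem{ct} I.~Corwin, F.~L.~Toninelli, \emph{Stationary measure of the
driven two-dimensional $q$-Whittaker particle system on the torus},
Electron. Commun. Probab. 21 (2016); arXiv:1509.01605.

\bibitem{dg} J.~F.~van Diejen, T.~G\"orbe, \emph{Elliptic Ruijsenaars
difference operators on bounded partitions}, arXiv:2106.06512.

\bibitem{ffnr} B.~Feigin, M.~Finkelberg, A.~Negut, L.~Rybnikov,
\emph{Yangians and cohomology rings of Laumon spaces}, Selecta Math. 17
(2011).

\bibitem{gs} V.~Gorin, M.~Shkolnikov, \emph{Multilevel Dyson Brownian
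motions via Jack polynomials}, Probab. Theory Related Fields 163 (2015).

\bibitem{kbi} V.~E.~Korepin, N.~M.~Bogoliubov, A.~G.~Izergin,
\emph{Quantum inverse scattering method and correlation functions},
Cambridge Univ. Press, 1993.

\bibitem{m} I.~G.~Macdonald, \emph{Symmetric functions and Hall
polynomials}, 2nd ed., Oxford Univ. Press, 1995.

\bibitem{np} M.~Nicoletti, L.~Petrov, \emph{Irreversible Markov dynamics
and hydrodynamics for KPZ states in the stochastic six vertex model},
Electron. J. Probab. 28 (2023).

\bibitem{ns} M.~Noumi, A.~Sano, \emph{An infinite family of higher-order
difference operators that commute with Ruijsenaars operators of type
$A$}, Lett. Math. Phys. 111 (2021); arXiv:2012.03135.

\bibitem{rs} N.~Reshetikhin, A.~Sridhar, \emph{Integrability of limit
shapes of the six vertex model}, Comm. Math. Phys. 356 (2017);
arXiv:1510.01053.

\bibitem{r} S.~N.~M.~Ruijsenaars, \emph{Complete integrability of
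relativistic Calogero--Moser systems and elliptic function identities},
Comm. Math. Phys. 110 (1987).

\bibitem{to} F.~L.~Toninelli, \emph{A $(2+1)$-dimensional growth process
with explicit stationary measures}, Ann. Probab. 45 (2017);
arXiv:1503.05339.

\bibitem{ts} A.~Tsymbaliuk, \emph{Quantum affine Gelfand--Tsetlin bases
and quantum toroidal algebra via $K$-theory of affine Laumon spaces},
Selecta Math. 16 (2010).

\bibitem{w} D.~E.~Wolf, \emph{Kinetic roughening of vicinal surfaces},
Phys. Rev. Lett. 67 (1991).

\bibitem{yy} C.~N.~Yang, C.~P.~Yang, \emph{One-dimensional chain of
anisotropic spin-spin interactions. I}, Phys. Rev. 150 (1966).

\end{thebibliography}

\end{document}
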